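\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, enumerate, fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Classification of tensor categories with the fusion rules\\ of a connected reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the semisimple tensor categories with the fusion rules of $\Rep(G)$, for every connected complex reductive group $G$. Each is a quantum group category, with one parameter for each simple factor, twisted by a $3$-cocycle on the character group of the centre. No pivotal, braided or unitary structure is assumed.
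\end{abstract}

\section{Introduction}

This paper concerns the problem of recovering a tensor category from the fusion rules of a Lie group. With no extra structure assumed, the problem was solved for $SL(2)$ by Fr\"ohlich and Kerler \cite{FK} and for $SL(N)$ by Kazhdan and Wenzl \cite{KW}. Braided or ribbon categories have been classified for $O(N)$ and $Sp(N)$ \cite{TW}, for $SO(N)$ \cite{Cop}, and for $G_2$ \cite{MW}. Pivotal categories have been classified for $SO(3)$ by Etingof and Ostrik \cite{EO}, using \cite{MPS}, and for $SO(4)$ by Copeland and Edie-Michell \cite{CE}. Yamashita has announced joint work extending \cite{KW} to the orthogonal and symplectic series \cite{Yam}. For a general simple group, Neshveyev and Yamashita \cite{NY2} ask whether the $3$-cocycle twists of the quantum group categories are the only unitary examples.

These classifications start from a small generating object and find a skein theory for its tensor powers, so each family of groups needs its own argument. We work instead with large highest weights. We study the two highest layers of $V_\lambda\otimes V_\mu$, which look the same for every group, and build the Chevalley generators of a quantum group out of them.

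The construction of these generators is modelled on that of Kazhdan and Lusztig \cite{KL}, as presented and developed by Neshveyev and Tuset \cite{NT1,NT2}. The intertwiner spaces we use are those of Etingof and Varchenko \cite{EV}. In these works the associator is known in advance and a braiding is available. Our task is to obtain what is needed from the fusion rules and rigidity alone.

Let $G$ be a connected complex reductive group with weight lattice $X$ and root lattice $Q$. We say that a semisimple tensor category \emph{has the fusion rules of $G$} if its simple objects are labelled by the dominant weights and multiply as in $\Rep(G)$. All equivalences are required to preserve these labels. Call a tuple $q=(q_c)$ of non-zero complex numbers, indexed by the simple normal subgroups $G_c$ of $G$, \emph{admissible} if for each $c$ one of the following holds:
\begin{itemize}
\item $q_c$ is not a root of unity;
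\item $q_c^2=1$;
\item $q_c^2=-1$ and $G_c\cong SO(2n+1)$ for some $n\geq1$.
\end{itemize}
Such a tuple gives a category $\Rep(G_q)$ with the fusion rules of $G$ (Definition~\ref{def:R}). The third case corresponds to the supergroup $OSp(1|2n)$. The category is graded by $X/Q$, so its associator can be multiplied by a $3$-cocycle $\phi$ on $X/Q$. We write $\Rep(G_q)^\phi$ for this \emph{twist}.

\begin{thm}\label{thm:main}
Let $G$ be a connected complex reductive group.
\begin{enumerate}
\item Every semisimple tensor category with the fusion rules of $G$ is monoidally equivalent to $\Rep(G_q)^\phi$ for some admissible $q$ and some $\phi\in H^3(X/Q,\C^\times)$.
\item If a twist of $\Rep(G_{q'})$ is equivalent to a twist of $\Rep(G_q)$, then $(q'_c)^2=q_c^{\pm2}$ for every $c$. Conversely, if this condition holds, then each twist of $\Rep(G_{q'})$ is equivalent to $\Rep(G_q)^\phi$ for exactly one class $\phi$.
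\end{enumerate}
\end{thm}

\begin{remark}
In particular all these categories are pivotal. For $G=SO(4)$, the classification in \cite{CE} for the fusion ring $K_{\infty,\infty}$ therefore holds without the pivotal hypothesis. Rigidity cannot be dropped, as the linearised category of crystals shows already for $SL(2)$.

Several of the papers above, including \cite{CE}, also treat the truncated fusion rings that occur at roots of unity. Our proof needs arbitrarily large weights, and we make no claim about those rings.
\end{remark}

Section~\ref{sec:prelim} constructs the examples and fixes notation. In Section~\ref{sec:local} we solve the pentagon equation in the two highest layers. For each simple root the solution is either degenerate, as it is for crystals, or gives a pair of Chevalley operators. Section~\ref{sec:rigid} uses rigidity to exclude the degenerate solutions. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:monoidal}.

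\section{Preliminaries}\label{sec:prelim}

Our conventions are those of \cite{EGNO}; thus tensor categories are $\C$-linear and rigid, with simple unit. We write $X_+$ for the dominant weights, $W$ for the Weyl group, $\alpha_i$ and $h_i$ for the simple roots and coroots, and $Q_+$ for the monoid generated by the $\alpha_i$. A dominant weight is \emph{large} if its values on all the $h_i$ are large. Put $\epsilon_i=(\alpha_i,\alpha_i)/2$, normalised to be $1$ on the short roots of each factor. Define $d_i\in\{1,2\}$ by $h_i(X)=d_i\Z$. Then $d_i=2$ exactly when $\alpha_i$ is the short simple root of a factor $SO(2n+1)$, $n\geq 1$.

\subsection{Tensor categories with the fusion rules of $G$}

It is convenient to allow multiparameter versions of the quantum group.

\begin{defn}\label{def:R}
A \emph{rank one datum} for $\alpha_i$ is a pair of characters $K_i,L_i:X\to\C^\times$ such that, with $z_i=K_i(\alpha_i)$,
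\[ L_i(\alpha_i)=z_i^{-1},\qquad K_i(\nu)/L_i(\nu)=z_i^{\nu(h_i)}, \]
and either $z_i$ is not a root of unity or $K_i=L_i$. We put $u_i=K_i-L_i$ in the first case and $u_i(\nu)=\nu(h_i)K_i(\nu)$ in the second. A \emph{datum} is a family of rank one data with $K_i(\alpha_j)L_j(\alpha_i)=1$ for all $i,j$.

Given a datum, $\Rr(K,L)$ is the category of finite dimensional $X$-graded spaces with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ such that $[E_i,F_j]=\delta_{ij}u_i$. Here a function on $X$ acts through the grading. It is a tensor category, by means of the Hopf algebra coproduct
\[ \Delta E_i=E_i\otimes L_i+1\otimes E_i,\qquad \Delta F_i=F_i\otimes1+K_i\otimes F_i. \]
For admissible $q$, we let $\Rep(G_q)$ be the category of the datum $K_i(\nu)=L_i(\nu)^{-1}=q_c^{\epsilon_i\nu(h_i)}$, where $\alpha_i$ is a root of $G_c$.
\end{defn}

\begin{lem}\label{lem:sl2}
Fix a rank one datum, and a finite dimensional $X$-graded space with operators $E_i,F_i$ as above satisfying $[E_i,F_i]=u_i$. If $v\neq0$ has weight $\nu$ and $E_iv=0$, then $n=\nu(h_i)\geq0$, $F_i^nv\neq0$ and $F_i^{n+1}v=0$.
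\end{lem}
\begin{proof}
We have $E_iF_i^{k+1}v=\sum_{s=0}^ku_i(\nu-s\alpha_i)\,F_i^kv$. Up to a non-zero factor, the sum equals $(z_i^{n-k}-1)(z_i^{k+1}-1)$ if $z_i$ has infinite order, and $(n-k)(k+1)$ if $z_i=1$. If $z_i=-1$ then $n$ is even, and the sum is $n-k$ for even $k$ and $k+1$ for odd $k$. In all cases it vanishes exactly when $k=n$. As $F_i$ is nilpotent, the claim follows.
\end{proof}

The next lemma is a form of the twisting construction in \cite{NY1}.

\begin{lem}\label{lem:twist}
If two data have the same numbers $z_i$, then $\Rr(K,L)$ is equivalent to a twist of $\Rr(K',L')$, by a functor preserving the underlying graded spaces.
\end{lem}
\begin{proof}
The characters $\gamma_i=K_i/K_i'=L_i/L_i'$ define a bicharacter $\gamma$ of $Q\times X$ which is alternating on $Q\times Q$. Choose a bicharacter $b_2$ of $X\times Q$ with $b_2(\alpha_i,\alpha_j)$ equal to $\gamma_i(\alpha_j)$ for $i<j$ and to $1$ otherwise. Put $b_1(\beta,\nu)=\gamma(\beta,\nu)b_2(\nu,\beta)$ for $\beta\in Q$. Then $b_1=b_2$ on $Q\times Q$. The formulas $E_i=b_1(\alpha_i,\nu)E_i'$ and $F_i=b_2(\nu,\alpha_i)^{-1}F_i'$, on vectors of weight $\nu$, give an isomorphism of linear categories $\Rr(K',L')\to\Rr(K,L)$.

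Since $b_1=b_2$ on $Q\times Q$, there is a function $C:X\times X\to\C^\times$ with
\[ C(\nu+\beta,\nu')=b_2(\nu',\beta)C(\nu,\nu'),\qquad C(\nu,\nu'+\beta)=b_1(\beta,\nu)C(\nu,\nu')\qquad(\beta\in Q). \]
These equations say that multiplication by $C$ intertwines the two tensor products. They also show that the coboundary of $C$ is $Q$-invariant in each variable, so it is a $3$-cocycle on $X/Q$.
\end{proof}

\begin{prop}\label{prop:R}
For any datum, $\Rr(K,L)$ is semisimple. Its simple objects are highest weight modules, one for each $\lambda\in X_+$, with characters given by Weyl's formula. It is equivalent to a twist of $\Rep(G_q)$ whenever $q_c^2=z_i$ for the short simple roots $\alpha_i$ of $G_c$.
\end{prop}
\begin{proof}
We have $z_i^{\alpha_j(h_i)}=K_i(\alpha_j)K_j(\alpha_i)=z_j^{\alpha_i(h_j)}$. Hence $z_i=q_c^{2\epsilon_i}$ for an admissible $q$, and Lemma~\ref{lem:twist} gives the last claim.

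The Serre relations hold on every object $N$, by the usual argument. For $i\neq j$, the vector $F_j$ of the module $\End(N)$ is killed by $E_i$, and hence by $F_i^{1-\alpha_j(h_i)}$. The relations among the $E_i$ follow symmetrically.

By Lemma~\ref{lem:twist} we may choose a convenient datum with the given $z_i$. If $q_c$ is not a root of unity we keep the one in Definition~\ref{def:R}, which gives $U_{q_c}(\mathfrak g_c)$. If $q_c^2=1$ we take $K_i=L_i=1$, which gives $U(\mathfrak g_c)$. If $q_c^2=-1$ we take $K_i=L_i=1$ for the long roots. For the short root we take $K_i=L_i$ to be the sign character which is $-1$ on this simple root only. Replacing $E_i$ by $E_iK_i$ then gives the presentation of $\mathfrak{osp}(1|2n)$ \cite{Kac}. In each case finite dimensional weight modules are completely reducible and the simple ones have the Weyl characters of $G_c$. See \cite{Jan} for quantum groups and \cite{DH,RS} for $\mathfrak{osp}(1|2n)$.
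\end{proof}

\subsection{Cartan components}

From now on $\Cc$ is a strict semisimple tensor category with the fusion rules of $G$ and simple objects $V_\lambda$. For $V\in\Cc$, let $V[\nu]$ be the $\nu$-weight space of the corresponding $G$-module. Put
\[ H_\lambda(V,\nu)=\Hom(V_{\lambda+\nu},V\otimes V_\lambda), \]
understood as zero if $\lambda+\nu$ is not dominant. We call $\lambda$ the \emph{base} of an element of this space. By \cite{PRV}, its dimension is that of the subspace of $V[\nu]$ killed, for all $j$, by the $(\lambda(h_j)+1)$-st power of the $j$-th raising operator. So it is at most $\dim V[\nu]$, with equality for large $\lambda$.

Choose \emph{Cartan maps} $\delta_{\lambda,\mu}:V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ and $m_{\lambda,\mu}:V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$ with $m\delta=1$. Then
\[ (\delta_{\kappa,\mu}\otimes1)\delta_{\kappa+\mu,\nu}=\omega(\kappa,\mu,\nu)\,(1\otimes\delta_{\mu,\nu})\delta_{\kappa,\mu+\nu} \]
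for a $3$-cocycle $\omega$ on $X_+$. Restriction $H^*(X,\C^\times)\to H^*(X_+,\C^\times)$ is an isomorphism \cite[X.4.1]{CaE}. So the class of $\omega$ is determined by its antisymmetrisation, an alternating tricharacter $\Omega$ of $X$. Given an ordered basis $x_1,x_2,\dots$ of $X$, we can rescale the Cartan maps so that
\begin{equation}\label{eq:omega}
\omega(\kappa,\mu,\nu)=\prod_{a<b<c}\Omega(x_a,x_b,x_c)^{\kappa_a\mu_b\nu_c}.
\end{equation}
Whenever $\Omega=1$ we take $\omega=1$.

When one simple root $\alpha$ is under discussion, we drop its index and put
\[ S=\{\lambda\in X_+:\lambda(h)>0\},\qquad \Xi=\{\lambda\in X_+:\lambda(h)=0\}. \]
The sets $S$ and $\Xi$ generate the groups $X$ and $\ker h$. The object $V_{\lambda+\mu-\alpha}$ occurs once in $V_\lambda\otimes V_\mu$ if $\lambda,\mu\in S$, and not at all otherwise. In the first case choose an inclusion $\tau_{\lambda,\mu}$ and a projection $\sigma_{\lambda,\mu}$ with $\sigma\tau=1$. In the second put $\tau=\sigma=0$.

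Let $f\in H_\lambda(V,\nu)$ and $\kappa=\lambda+\nu$. For $x:V_{\kappa'}\to V_\kappa\otimes M$ and $y:V_\lambda\otimes M\to V_{\lambda'}$, write $[y|f|x]=(1_V\otimes y)(f\otimes1_M)x$. Taking $M=V_\mu$ gives four operators, all natural in $V$:
\[ T_\mu f=[m|f|\delta],\qquad \sE_\mu f=[\sigma|f|\delta],\qquad \sF_\mu f=[m|f|\tau],\qquad \sG_\mu f=[\sigma|f|\tau]. \]
They change the weight $\nu$ by $0,\alpha,-\alpha,0$ respectively. A composite of two of them is a bracket with $M=V_\mu\otimes V_{\mu'}$, and is evaluated by decomposing $M$ into simple objects. For example, $T_{\mu'}T_\mu$ is a non-zero multiple of $T_{\mu+\mu'}$, and equals it if $\omega=1$.

For $f\in H_\lambda(V',\nu')$ and $g\in H_{\lambda+\nu'}(V,\nu)$ put $g*f=(1\otimes f)g$. This product is associative, and it identifies $H_\lambda(V\otimes V',\zeta)$ with $\bigoplus_{\nu+\nu'=\zeta}H_{\lambda+\nu'}(V,\nu)\otimes H_\lambda(V',\nu')$. Decomposing $V_{\lambda+\nu'}\otimes V_\mu$ into its summands $V_{\lambda+\nu'+\mu-\gamma}$, $\gamma\in Q_+$, gives
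\begin{align}
T_\mu(g*f)&=T_\mu g*T_\mu f+\cdots,\label{eq:Tprod}\\
\sF_\mu(g*f)&=\sF_\mu g*T_\mu f+\sG_\mu g*\sF_\mu f+\cdots.\label{eq:Fprod}
\end{align}
In the term indexed by $\gamma$, the second factor has weight $\nu'-\gamma$. The displayed terms are those with $\gamma=0$ and, in \eqref{eq:Fprod}, $\gamma=\alpha$.

The classification has three steps.

\medskip\noindent\textbf{Step 1.} Show that the spaces $H_\lambda(V,\nu)$ stabilise under the $T_\mu$, and that $\sE,\sF$ can be normalised to Chevalley operators on the limit, provided certain $6j$-symbols are non-zero.

\medskip\noindent\textbf{Step 2.} Deduce from rigidity that these symbols are non-zero.

\medskip\noindent\textbf{Step 3.} Give the resulting functor to $\Rr(K,L)$ a monoidal structure.

\section{Highest Weight Calculations}\label{sec:local}

This section does not use rigidity.

\subsection{The stable range}

\begin{prop}\label{prop:stable}
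Let $V\in\Cc$. For all large $\lambda$, the map $T_\mu:H_\lambda(V,\nu)\to H_{\lambda+\mu}(V,\nu)$ is bijective for every $\nu\in X$ and $\mu\in X_+$.
\end{prop}
\begin{proof}
Fix a strictly dominant $\mu_0$, and let $r(V,\nu)$ be the dimension of the direct limit of the spaces $H_{\lambda+n\mu_0}(V,\nu)$ under $T_{\mu_0}$. It equals $\lim_\lambda\lim_\mu\operatorname{rank}(T_\mu|H_\lambda(V,\nu))$, so it does not depend on the starting point $\lambda$. Clearly $r(V,\nu)\leq\dim V[\nu]$, and it suffices to prove equality.

Put $r(V)=\sum_\nu r(V,\nu)$. This is additive in $V$. By \eqref{eq:Tprod} and exactness of direct limits, $r(V\otimes V')=r(V)r(V')$. Also $r(V_\eta)\geq1$, since $T_\mu\delta_{\eta,\lambda}$ is a non-zero multiple of $\delta_{\eta,\lambda+\mu}$. So $r(V)^n$ is at least the number of simple summands of $V^{\otimes n}$.

Let $N=\sum_\nu\dim V[\nu]$. By Weyl's dimension formula, the classical dimensions of these summands are bounded by a polynomial $p(n)$. Hence $r(V)^n\geq N^n/p(n)$ for all $n$, and $r(V)\geq N$.
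\end{proof}

\subsection{The second layer}

Fix a simple root $\alpha$, and put
\[ H(\lambda_1,\dots,\lambda_n)=\Hom(V_{\lambda_1+\dots+\lambda_n-\alpha},V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}). \]
For $0\leq a<b<c\leq n$, let $\ell_{abc}$ be the subspace spanned by a composite of maps $\delta$ and one map $\tau$, where $\tau$ separates the legs $a+1,\dots,b$ from the legs $b+1,\dots,c$. It is a line if both groups of legs have total weight in $S$, and zero otherwise.

Bracketings of the tensor product correspond to triangulations of the polygon with vertices $0,\dots,n$. Each triangulation decomposes $H$ as the direct sum of its $\ell_{abc}$. Omitting a vertex gives a space $H$ with fewer legs, which embeds in the given one compatibly with these lines.

For three legs we use the vectors
\[ a_1=(\tau\otimes1)\delta\in\ell_{012},\quad a_2=(\delta\otimes1)\tau\in\ell_{023},\quad b_1=(1\otimes\tau)\delta\in\ell_{123},\quad b_2=(1\otimes\delta)\tau\in\ell_{013}. \]
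If the three weights are in $S$, then $(a_1,a_2)$ and $(b_1,b_2)$ are bases. Their dual bases are $a_1^*=m(\sigma\otimes1)$, $a_2^*=\sigma(m\otimes1)$ and $b_1^*=m(1\otimes\sigma)$, $b_2^*=\sigma(1\otimes m)$.

\begin{lem}\label{lem:lines}
Let $\kappa,\mu,\nu\in S$. Which of the four lines in $H(\kappa,\mu,\nu)$ coincide depends only on $\kappa(h),\mu(h),\nu(h)$. Moreover $\ell_{012}\neq\ell_{123}$ and $\ell_{023}\neq\ell_{013}$.
\end{lem}
\begin{proof}
Suppose that a leg has weight in $\Xi$. Comparing the two triangulations of a quadrilateral shows that exchanging the two ends of this leg changes no $\ell_{abc}$. So an element of $\Xi$ can be added to an outer leg, or moved from one leg to the next, without affecting coincidences. This gives the first claim.

Call the triple of values $(k,l,n)$ \emph{bad} if $\ell_{012}=\ell_{123}$. We work with four legs in $S$, and write $\Pi_a$ for the plane obtained by omitting the vertex $a$. These five planes are distinct, since any two are spanned by lines from one triangulation of the pentagon.

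If the first three legs are bad, then $\ell_{012}\subset\Pi_0\cap\Pi_3=\ell_{124}$. So badness persists when $n$ increases, and by symmetry when $k$ increases. Next let $(k,l,n)$ be bad and take legs with values $k,l,l,n$. Then $\ell_{012}=\ell_{124}$ and $\ell_{023}=\ell_{234}$, so $\Pi_4=\Pi_0$. This is absurd.

Hence there are no bad triples. The same result for $\Cc^{\mathrm{op}}$ says that $a_1^*$ and $b_1^*$ are not proportional. Their kernels are $\ell_{023}$ and $\ell_{013}$.
\end{proof}

To write down the pentagon equation we must keep track of $\omega$. Choose the basis in \eqref{eq:omega} with $\alpha\in\Z x_1$. Then $\omega(\cdot,\alpha,\cdot)=\omega(\cdot,\cdot,\alpha)=1$. Put $\beta(\mu,\nu)=\omega(\alpha,\mu,\nu)$, so that $\Omega(\alpha,\mu,\nu)=\beta(\mu,\nu)/\beta(\nu,\mu)$.

\begin{lem}\label{lem:pent}
The maps $\tau$ can be normalised so that, for some $A,B:S\times S\to\C$, we have in $H(\kappa,\mu,\nu)$
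\begin{equation}\label{eq:AB}
\omega(\kappa,\mu,\nu)^{-1}a_2=A(\kappa,\mu)t_1+t_2,\qquad b_2=\beta(\mu,\nu)t_1+B(\mu,\nu)t_2,
\end{equation}
where $t_1=\omega(\kappa,\mu,\nu)^{-1}a_1$ and $t_2=b_1$. These functions satisfy $A(\kappa,\mu)B(\mu,\nu)\neq\beta(\mu,\nu)$ and
\begin{align}
A(\kappa+\mu,\nu)A(\kappa,\mu)&=\beta(\mu,\nu)A(\kappa,\mu+\nu),\label{eq:p1}\\
A(\kappa+\mu,\nu)&=A(\mu,\nu)+A(\kappa,\mu+\nu)B(\mu,\nu).\label{eq:p2}
\end{align}
\end{lem}
\begin{proof}
Let $\delta_{\lambda_1,\dots,\lambda_n}$ be the iterated Cartan map, bracketed from the right, and let $\lambda_{>k}=\sum_{j>k}\lambda_j$. In $H(\lambda_1,\dots,\lambda_n)$ put
\[ t_k=\omega(\lambda_k,\lambda_{k+1},\lambda_{>k+1})^{-1}(1\otimes\tau_{\lambda_k,\lambda_{k+1}}\otimes1)\,\delta_{\lambda_1,\dots,\lambda_k+\lambda_{k+1}-\alpha,\dots,\lambda_n}. \]
Let $\partial_k=\omega(\kappa,\mu,\lambda_{>k})^{-1}(1\otimes\delta_{\kappa,\mu}\otimes1)$ be the operation which splits the leg $\lambda_k=\kappa+\mu$. By trilinearity of $\omega$, the result of several splittings does not depend on their order.

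By Lemma~\ref{lem:lines}, $t_1,t_2$ is a basis of $H(\kappa,\mu,\nu)$. So we can write
\[ \partial_1\tau=A_{\kappa,\mu,\nu}t_1+P_{\kappa,\mu,\nu}t_2,\qquad \partial_2\tau=\beta(\mu,\nu)R_{\kappa,\mu,\nu}t_1+B_{\kappa,\mu,\nu}t_2, \]
and $P,R$ are non-zero. Adding a leg on the right or left and reassociating gives, in $H(\kappa,\mu,\nu,\xi)$,
\begin{align*}
\partial_1t_1&=\beta(\nu,\xi)^{-1}A_{\kappa,\mu,\nu}t_1+P_{\kappa,\mu,\nu}t_2,&\partial_1t_2&=t_3,\\
\partial_2t_1&=\beta(\nu,\xi)^{-1}\beta(\mu,\nu)R_{\kappa,\mu,\nu}t_1+B_{\kappa,\mu,\nu}t_2,&\partial_2t_2&=A_{\mu,\nu,\xi}t_2+P_{\mu,\nu,\xi}t_3,\\
\partial_3t_1&=t_1,&\partial_3t_2&=\beta(\nu,\xi)R_{\mu,\nu,\xi}t_2+B_{\mu,\nu,\xi}t_3.
\end{align*}
The factor $\beta(\nu,\xi)^{-1}$ comes from $\omega(\kappa+\mu-\alpha,\nu,\xi)$. These formulas show that $t_1,t_2,t_3$ span this three dimensional space, so they form a basis.

Now compare the coefficients of $t_3$ in $\partial_1\partial_1\tau=\partial_2\partial_1\tau$, of $t_1$ in $\partial_2\partial_2\tau=\partial_3\partial_2\tau$, and of $t_2$ in $\partial_3\partial_1\tau=\partial_1\partial_2\tau$. We obtain
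\begin{gather*}
P_{\kappa+\mu,\nu,\xi}=P_{\kappa,\mu+\nu,\xi}P_{\mu,\nu,\xi},\qquad R_{\kappa,\mu+\nu,\xi}R_{\kappa,\mu,\nu}=R_{\kappa,\mu,\nu+\xi},\\
P_{\kappa,\mu,\nu+\xi}R_{\mu,\nu,\xi}=R_{\kappa+\mu,\nu,\xi}P_{\kappa,\mu,\nu}.
\end{gather*}
Thus $\tau_{\mu,\nu}\mapsto P_{\kappa,\mu,\nu}^{-1}\tau_{\kappa+\mu,\nu}$ and $\tau_{\kappa,\mu}\mapsto R_{\kappa,\mu,\nu}^{-1}\tau_{\kappa,\mu+\nu}$ define a directed system of isomorphisms between the lines $\C\tau$. Choosing the $\tau$ compatibly with it makes $P=R=1$.

The other two coefficients in $\partial_3\partial_1\tau=\partial_1\partial_2\tau$ now show that $A$ is independent of its last argument and $B$ of its first. The other two in $\partial_1\partial_1\tau=\partial_2\partial_1\tau$ are \eqref{eq:p1} and \eqref{eq:p2}. The inequality expresses $\ell_{023}\neq\ell_{013}$.
\end{proof}

\begin{defn}
The root $\alpha$ is \emph{non-degenerate} if $A$ and $B$ never vanish. Equivalently, the four lines in $H(\kappa,\mu,\nu)$ are distinct for all $\kappa,\mu,\nu\in S$.
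\end{defn}

\begin{lem}\label{lem:solve}
\begin{enumerate}[(a)]
\item If $A$ vanishes somewhere, then it vanishes identically.
\item If $\alpha$ is non-degenerate, then $\Omega(\alpha,\cdot,\cdot)=1$.
\item If $\alpha$ is non-degenerate and $\omega=1$, then
\[ A(\kappa,\mu)=\frac{u(\kappa)}{u(\kappa+\mu)},\qquad B(\mu,\nu)=\frac{D(\mu)u(\nu)}{u(\mu+\nu)}. \]
Here $D=KL$ for characters $K,L$ of $X$, and either $u=K-L$, or $K=L$ and $u/K$ is additive. The function $u$ has no zero on $S$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Equations \eqref{eq:p1} and \eqref{eq:p2} give
\[ A(\kappa+\mu,\nu)\big(1-A(\kappa,\mu)B(\mu,\nu)/\beta(\mu,\nu)\big)=A(\mu,\nu). \]
So the vanishing of $A(\kappa,\nu)$ does not depend on $\kappa$. By \eqref{eq:p1} it is unchanged when $\nu$ is replaced by a positive multiple. By Lemma~\ref{lem:lines} it depends only on $\nu(h)$.

(b) By \eqref{eq:p1}, $A/\beta$ is a $1$-cocycle on the directed set $S$. Hence $A(\kappa,\mu)=\beta(\kappa,\mu)u(\kappa)/u(\kappa+\mu)$ for some $u:S\to\C^\times$. On functions on $S$ define $(\Theta_\mu g)(\kappa)=g(\kappa+\mu)/\beta(\kappa,\mu)$, so that $\Theta_\mu\Theta_\nu=\beta(\mu,\nu)^{-1}\Theta_{\mu+\nu}$. Then \eqref{eq:p2} reads
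\begin{equation}\label{eq:three}
\beta(\mu,\nu)\,\Theta_\mu u=A(\mu,\nu)\,\Theta_{\mu+\nu}u+B(\mu,\nu)\,u.
\end{equation}
All three coefficients are non-zero. Therefore $U=\operatorname{span}(u,\Theta_\mu u)$ is independent of $\mu\in S$, and each $\Theta_\mu$ acts invertibly on $U$.

These operators commute up to the scalars $\Omega(\alpha,\mu,\nu)^{\pm1}$. If $\dim U=1$ the scalars are $1$. If $\dim U=2$, taking determinants shows that they are $\pm1$. Then all the $\Theta_\nu$ commute with $\Theta_{2\mu}$, which is not a scalar because $u$ and $\Theta_{2\mu}u$ span $U$. The commutant of a non-scalar $2\times2$ matrix is commutative, so again the scalars are $1$.

(c) Now $U$ is a representation of $X$ by translations. Evaluation at $\kappa\in S$, composed with $\Theta_\kappa^{-1}$, is independent of $\kappa$. So the functions in $U$ extend to $X$ as matrix coefficients, and \eqref{eq:three} holds on $X$. Evaluating it at $0$ gives $u(0)=0$. A matrix coefficient of a representation of dimension at most two which vanishes at $0$ has, up to a scalar, one of the stated forms. Both forms satisfy
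\begin{equation}\label{eq:sine}
u(\kappa+\mu)u(\mu+\nu)-u(\mu)u(\kappa+\mu+\nu)=D(\mu)u(\kappa)u(\nu)\qquad(\kappa,\mu,\nu\in X).
\end{equation}
Comparing with \eqref{eq:three} gives the formula for $B$.
\end{proof}

\subsection{Chevalley operators}

In this subsection $\omega=1$. Define
\[ \Phi(V)=\bigoplus_\nu\Phi(V)_\nu,\qquad \Phi(V)_\nu=\varinjlim_\lambda H_\lambda(V,\nu), \]
with the limit taken along the $T_\mu$. By Proposition~\ref{prop:stable}, $\Phi(V_\lambda)$ has the Weyl character of highest weight $\lambda$.

Let $\alpha$ be non-degenerate. For $f\in H_\lambda(V,\nu)$ with $\lambda$, $\kappa=\lambda+\nu$ and $\mu$ in $S$, put
\[ Ef=e(\lambda,\mu)\,\sE_\mu f,\qquad Ff=-u(\kappa)\,\sF_\mu f,\qquad\text{where}\quad e(\lambda,\mu)=\frac{u(\lambda+\mu)}{D(\lambda)u(\mu)}. \]

\begin{prop}\label{prop:EF}
These formulas define operators on $\Phi(V)$, natural in $V$. For non-degenerate roots $\alpha_i,\alpha_j$ we have $[E_i,F_j]=\delta_{ij}u_i$. Each pair $(K_i,L_i)$ is a rank one datum, and $u_i$ may be scaled to be as in Definition~\ref{def:R}.
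\end{prop}
\begin{proof}
Write $B=B(\mu,\mu')$, $A_\kappa=A(\kappa,\mu)$ and $\mu''=\mu+\mu'$. By \eqref{eq:AB}, in $H(\kappa,\mu,\mu')$ and in the dual of $H(\lambda,\mu,\mu')$ we have
\begin{align*}
a_1&=b_2-Bb_1,& a_2&=A_\kappa b_2+(1-A_\kappa B)b_1,\\
a_2^*&=Bb_2^*+b_1^*,& a_1^*&=(1-A_\lambda B)b_2^*-A_\lambda b_1^*.
\end{align*}
Decomposing $V_\mu\otimes V_{\mu'}$ therefore gives
\begin{align*}
T_{\mu'}\sF_\mu&=\sF_{\mu''},&\sF_{\mu'}T_\mu&=A_\kappa\sF_{\mu''},\\
T_{\mu'}\sE_\mu&=(1-A_\lambda B)\sE_{\mu''},&\sE_{\mu'}T_\mu&=B\sE_{\mu''}.
\end{align*}
By Lemma~\ref{lem:solve} and \eqref{eq:sine},
\begin{gather*}
u(\kappa+\mu)A_\kappa=u(\kappa),\qquad 1-A_\kappa B=\frac{u(\mu)u(\kappa+\mu'')}{u(\kappa+\mu)u(\mu'')},\\
e(\lambda,\mu)(1-A_\lambda B)=e(\lambda,\mu'')=e(\lambda+\mu,\mu')B.
\end{gather*}
So $E$ and $F$ are well defined on the limit.

For the commutator, take $\lambda,\mu,\mu'$ large and put $g=[\sigma^i_{\lambda,\mu''}|f|\tau^j_{\kappa,\mu''}]$. Superscripts indicate the root. In $\Phi(V)$ we find
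\begin{align*}
\sE^i_{\mu'}\sF^j_\mu f&=[a_2^{i*}|f|a_1^j]=B^i(g-\delta_{ij}f),\\
\sF^j_{\mu'}\sE^i_\mu f&=[a_1^{i*}|f|a_2^j]=(1-A^i_\lambda B^i)A^j_\kappa\,g-\delta_{ij}A^i_\lambda(1-A^i_\kappa B^i)f.
\end{align*}
After normalisation, the coefficient of $g$ in both lines is $-u_j(\kappa)e_i(\lambda,\mu'')$. So $[E_i,F_j]=0$ for $i\neq j$, and by \eqref{eq:sine}
\[ [E,F]f=\frac{u(\kappa)u(\lambda+\mu'')-u(\lambda)u(\kappa+\mu'')}{D(\lambda)u(\mu'')}\,f=u(\nu)f. \]

For $\xi\in\Xi$, both $E$ and $F$ kill the highest weight vector of $\Phi(V_\xi)$, so $u(\xi)=0$. Thus $K/L$, or the additive function $u/K$, factors through $h$. Write $K(\nu)/L(\nu)=y^{\nu(h)/d}$. If $K\neq L$ then $y$ is not a root of unity, because $u$ has no zero on $S$.

Finally take $\lambda\in X_+$ with $\lambda(h)=d$. The trace of $[E,F]$ on the top $\alpha$-string of $\Phi(V_\lambda)$ is zero, so $u(\lambda)+u(\lambda-d\alpha)=0$. In both cases this says $L(\alpha)^dy=1$. Hence $K(\alpha)L(\alpha)=1$ and $K(\alpha)^d=y$.
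\end{proof}

\section{Non-degeneracy}\label{sec:rigid}

This section is the only place where rigidity of $\Cc$ is used.

\begin{prop}\label{prop:nondeg}
Every simple root is non-degenerate.
\end{prop}

Reversing the tensor product exchanges the conditions $A\neq0$ and $B\neq0$. So by Lemma~\ref{lem:solve}(a) we may assume, for a contradiction, that $A=0$ identically. That is, $\ell_{023}=\ell_{123}$ for all triples in $S$. The weights in the root lattice of the simple factor containing $\alpha$ span a tensor subcategory with the same property. We may therefore also assume that $G$ is simple and adjoint.

The idea is as follows. The operator $\sF$ is non-zero on highest weight vectors whose base lies in $\Xi$. We carry this property across the weight polytope to its lowest edge, where duality shows that it fails.

\subsection{Extremal weights}

\begin{lem}\label{lem:deg}
We have $\sF_{\mu'}T_\mu=0$ for all $\mu,\mu'\in S$. For given $V$ and large $\lambda$, and all $\mu\in S$, the operator $\sF_\mu$ is zero on $H_\lambda(V,\nu)$ and $\sG_\mu$ is injective there.
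\end{lem}
\begin{proof}
The vector $a_2\in H(\kappa,\mu,\mu')$ is a non-zero multiple of $b_1$. This holds by assumption if $\kappa\in S$, and trivially if $\kappa\in\Xi$. Hence $\sF_{\mu'}T_\mu f=[m(m\otimes1)|f|a_2]=0$. Also $a_2^*b_1\neq0$, so $\sG_{\mu'}T_\mu f=[a_2^*|f|a_2]$ is a non-zero multiple of $T_{\mu+\mu'-\alpha}f$. Now apply Proposition~\ref{prop:stable}.
\end{proof}

For $\zeta\in X$, let $V(\zeta)$ be the simple object with highest weight in $W\zeta$. If $\lambda$ and $\lambda+\zeta$ are dominant, then $H_\lambda(V(\zeta),\zeta)$ is a line; let $f_\zeta$ span it. Suppose that $\zeta',\zeta$ lie in one closed Weyl chamber. Then the weight $\zeta'+\zeta$ has multiplicity one in $V(\zeta')\otimes V(\zeta)$. So, up to a scalar, $f_{\zeta'}*f_\zeta$ is the element $f_{\zeta'+\zeta}$ of the Cartan component.

Call a weight $\zeta$ with $\zeta(h)>0$ \emph{active} if $\sF_\mu f_\zeta\neq0$ for all $\mu\in S$ and all bases $\lambda\in\Xi$ which are large on the other coroots. A dominant $\zeta\in S$ is active. Indeed $f_\zeta=\delta_{\zeta,\lambda}$, and $\ell_{023}=\ell_{013}\neq0$ in $H(\zeta,\lambda,\mu)$.

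Call $(\zeta',\zeta)$ \emph{clean} if there is no $\gamma\in Q_+\setminus\{0,\alpha\}$ for which $\zeta'+\gamma-\alpha$ is a weight of $V(\zeta')$ and $\zeta-\gamma$ is a weight of $V(\zeta)$. For a clean pair, only the two displayed terms occur in \eqref{eq:Fprod} for $f_{\zeta'}*f_\zeta$.

\begin{lem}\label{lem:move}
Let $\zeta',\zeta$ lie in a closed chamber on which $h\geq0$, with $\zeta(h)$ sufficiently large in terms of $\zeta'$. If $\zeta$ is active then so is $\zeta'+\zeta$. The converse holds if $(\zeta',\zeta)$ is clean.
\end{lem}
\begin{proof}
In $f_{\zeta'}*f_\zeta$ the base of $f_{\zeta'}$ is $\lambda+\zeta$, which is large. By Lemma~\ref{lem:deg}, $\sF_\mu f_{\zeta'}=0$ and $\sG_\mu f_{\zeta'}\neq0$. The terms of \eqref{eq:Fprod} lie in distinct direct summands, so both claims follow.
\end{proof}

\begin{lem}\label{lem:gallery}
Suppose that $G$ has rank at least two and that $\alpha$ is not the long simple root of $G_2$. If $\zeta\in-s_\alpha X_+$ and $\zeta(h)>0$, then all large multiples of $\zeta$ are active.
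\end{lem}
\begin{proof}
Let $C_0$ be the dominant chamber. Inside the hyperplane $h=0$, take a generic segment from the wall of $C_0$ to the opposite of that wall. Push it slightly, and generically, into the half space $h>0$. It then passes through chambers $C_0,C_1,\dots,C_N=-s_\alpha C_0$, crossing one wall at a time.

Consider one of these chambers, $wC_0$. There are two possibilities.
\begin{itemize}
\item The hyperplane $h=0$ is a wall of it, so $w^{-1}\alpha$ is simple. This is the case for $C_0$ and $C_N$.
\item Its entry and exit walls meet in a face of codimension two contained in $h=0$. Let these walls correspond to the simple roots $\alpha_a$ and $\alpha_b$ respectively. Then $w^{-1}\alpha$ is a positive combination of $\alpha_a$ and $\alpha_b$. Since the segment starts in $C_0$, we have $w\alpha_a<0<w\alpha_b$.
\end{itemize}
We claim that $(\zeta',\zeta)$ is clean for all $\zeta',\zeta$ in the chamber in the first case, and for $\zeta'$ on the entry wall and $\zeta$ on the exit wall in the second.

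Suppose that $\gamma$ violates this, and put $\gamma_1=w^{-1}\gamma$ and $\gamma_2=w^{-1}(\alpha-\gamma)$. Then $w^{-1}\zeta-\gamma_1$ is a weight of $V_{w^{-1}\zeta}$, and $w^{-1}\zeta'-\gamma_2$ is a weight of $V_{w^{-1}\zeta'}$. So $\gamma_1,\gamma_2$ are non-zero elements of $Q_+$ with sum $w^{-1}\alpha$. This rules out the first case.

In the second case both lie in the span of $\alpha_a,\alpha_b$. Now $\gamma_1$ is not a multiple of $\alpha_b$, since $w^{-1}\zeta$ vanishes on $h_b$. It is not a multiple of $\alpha_a$, since $w\gamma_1\in Q_+$. Similarly $\gamma_2$ is not a multiple of $\alpha_a$, since $w^{-1}\zeta'$ vanishes on $h_a$. It is not a multiple of $\alpha_b$, since $w\gamma_2=\alpha-\gamma\notin Q_+$. So both coefficients of $w^{-1}\alpha$ are at least $2$. The only such root in rank two is the highest root of $G_2$, which is long. This proves the claim.

For $0\leq k<N$ choose a weight $\zeta_k\in C_k\cap C_{k+1}$ with $\zeta_k(h)>0$, and let $\zeta_N$ be the given weight. We show by induction that all large multiples of $\zeta_k$ are active. This holds for $\zeta_0$, which is dominant. For $k>0$, fix an active multiple $\zeta'$ of $\zeta_{k-1}$ which is large in terms of $\zeta_k$. Applying the first part of Lemma~\ref{lem:move} repeatedly shows that $\zeta'+n\zeta_k$ is active for all $n\geq0$. The pair $(\zeta',n\zeta_k)$ is clean, so by the second part $n\zeta_k$ is active for large $n$.
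\end{proof}

\subsection{Proof of Proposition~\ref{prop:nondeg}}

\emph{Case 1: $d=1$, and $\alpha$ is not the long root of $G_2$.} As $G$ is adjoint, its rank is then at least two. Choose $\eta\in X_+$ with $\eta(h)=1$, and put $\zeta=-s_\alpha\eta=\alpha-\eta$. Then $V(\zeta)$ is dual to $V_\eta$.

Let $\lambda$ be any base and $\kappa=\lambda+\zeta$. Under the adjunction
\[ \Hom(V_\kappa,V(\zeta)\otimes V_\lambda)\cong\Hom(V_\eta\otimes V_\kappa,V_\lambda), \]
$f_\zeta$ corresponds to a multiple of $\sigma_{\eta,\kappa}$. So $\sF_\mu f_\zeta$ corresponds to a multiple of
\[ m(\sigma_{\eta,\kappa}\otimes1)(1\otimes\tau_{\kappa,\mu}):V_\eta\otimes V_{\kappa+\mu-\alpha}\to V_{\eta+\kappa+\mu-\alpha}. \]
This map is determined by its composite with $\delta$, which is $a_1^*b_1$. That vanishes, because $b_1\in\ell_{023}$.

Hence $\sF_\mu f_\zeta=0$ at every base. The pairs $(\zeta,n\zeta)$ are clean, so \eqref{eq:Fprod} and induction give $\sF_\mu f_{n\zeta}=0$ for all $n$. This contradicts Lemma~\ref{lem:gallery}.

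\medskip
\emph{Case 2: $G=SO(3)$.} Let $V=V_\alpha$, so that $V\otimes V\cong V_{2\alpha}\oplus V\oplus\mathbf 1$. Fix duality maps $\mathrm{ev}$ and $\mathrm{coev}$ for the self-dual object $V$. In $\End(V\otimes V)$ consider
\[ p=\mathrm{coev}\circ\mathrm{ev},\qquad I=\tau\sigma,\qquad I'=(\sigma\otimes1)(1\otimes\tau). \]
The space $\Hom(\mathbf 1,V^{\otimes3})$ is a line. So one-click rotation exchanges $1$ with $p$, and $I$ with $I'$, up to non-zero scalars.

Since $a_1^*b_1=0$, the map $I'$ vanishes on $V_{2\alpha}$. Thus $I'=aI+bp$. Rotating this equation and restricting to $V_{2\alpha}$ gives $b=0$, and so $I'\circ\mathrm{coev}=0$. But $(1\otimes\tau)\mathrm{coev}$ is a non-zero multiple of $(\tau\otimes1)\mathrm{coev}$. Hence $I'\circ\mathrm{coev}$ is a non-zero multiple of $\mathrm{coev}$, a contradiction.

\medskip
\emph{Case 3: $\alpha$ is the short root of $SO(2n+1)$ with $n\geq2$, or the long root of $G_2$.} All other simple roots are non-degenerate by Case 1. The simple roots form a basis of $X$, so Lemma~\ref{lem:solve}(b) gives $\Omega=1$. We take $\omega=1$. Let $\alpha'$ be the neighbour of $\alpha$, and mark its data with primes. Proposition~\ref{prop:EF} applies to $\alpha'$. In both cases there is $\varpi\in X_+$ with $\varpi(h)=-\alpha'(h)$ which vanishes on the other simple coroots.

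Choose $\eta_1\in X_+$ with $k=\eta_1(h')>-\alpha(h')$. Let $\eta_2$ be a large multiple of $\varpi$, and put $\eta=\eta_1+\eta_2$. By Lemma~\ref{lem:move}, the weight $\zeta=s_{\alpha'}\eta_1+\eta_2=\eta-k\alpha'$ is active. Take $\lambda,\xi\in\Xi$ large on the other coroots, and take $\mu$ large. Put $f=f_\zeta\in H_\lambda(V_\eta,\zeta)$ and $\kappa=\lambda+\zeta$. Then $\sF_\mu f$ is a non-zero vector of $\Phi(V_\eta)$.

The element $\sE'_\xi f$ has weight $\eta-(k-1)\alpha'$. Its base is $\lambda_1+\varpi$, where $\lambda_1=\lambda+\xi-\alpha'-\varpi$ is dominant. No weight of $V_\varpi$ other than $\varpi$ lies in $\varpi+\Z\alpha'$. So on this weight $T_\varpi$ is the entire associator of $V_\eta\otimes V_{\lambda_1}\otimes V_\varpi$, and is bijective. Hence $\sE'_\xi f$ lies in the image of $T_\varpi$, and Lemma~\ref{lem:deg} gives $\sF_\mu\sE'_\xi f=0$.

Put $g=[\sigma'_{\lambda,\xi+\mu}|f|\tau_{\kappa,\xi+\mu}]$. Since $\xi(h)=0$, the vector $a_2\in H(\kappa,\xi,\mu)$ is a non-zero multiple of $b_2$. Also $a_1'^*b_2'\neq0$, by Lemma~\ref{lem:lines} for $\alpha'$. So $\sF_\mu\sE'_\xi f=[a_1'^*|f|a_2]$ is a non-zero multiple of $g$, and $g=0$.

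Likewise $a_1\in H(\kappa,\mu,\xi)$ is a multiple of $b_2$. So $\sE'_\xi\sF_\mu f=[a_2'^*|f|a_1]$ is a multiple of $g$, and vanishes. Thus $E'$ kills the non-zero vector $\sF_\mu f$. Its weight takes the value $-k-\alpha(h')<0$ on $h'$, which contradicts Lemma~\ref{lem:sl2}. \qed

\section{Monoidal Classification}\label{sec:monoidal}

\subsection{Reconstruction}

By Proposition~\ref{prop:nondeg} and Lemma~\ref{lem:solve}(b), $\Omega$ factors through $X/Q$. Formula \eqref{eq:omega}, applied to a decomposition of $X/Q$ into cyclic groups, gives a $3$-cocycle on $X/Q$ with antisymmetrisation $\Omega$. After twisting $\Cc$ we may therefore assume that $\omega=1$. Proposition~\ref{prop:EF} then provides operators $E_i,F_i$ for all $i$.

We are free to exchange $K_i$ and $L_i$ for any $i$, since this only changes $u_i$ and $F_i$ by a sign.

\begin{lem}\label{lem:datum}
After such exchanges, the pairs $(K_i,L_i)$ form a datum.
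\end{lem}
\begin{proof}
Let $v$ be a highest weight vector of $\Phi(V_\lambda)$, and let $i\neq j$.

Suppose first that $\alpha_j(h_i)=0$, and take $\lambda$ strictly dominant. The weight space $\lambda-\alpha_i-\alpha_j$ is a line, and $E_jF_iF_jv=u_j(\lambda)F_iv\neq0$. So $E_j$ is injective on this line, which gives
\[ u_j(\lambda-\alpha_i)F_iF_jv=u_j(\lambda)F_jF_iv. \]
Applying $E_i$ yields $u_j(\lambda-\alpha_i)u_i(\lambda-\alpha_j)=u_j(\lambda)u_i(\lambda)$. This says that $K_i(\alpha_j)L_j(\alpha_i)=1$, whichever orderings are used.

Now let $i,j$ be adjacent, labelled so that $\alpha_j(h_i)=-1$. Then $d_i=1$, and we take $\lambda(h_i)=2$. Put $a=K_i(\alpha_j)^{-1}$ and $b=L_i(\alpha_j)^{-1}$, so that $a=z_ib$. Consider
\[ y=\big(F_i^2F_j-(a+b)F_iF_jF_i+ab\,F_jF_i^2\big)v. \]
The values of $u_i$ at $\lambda$, $\lambda-\alpha_i$, $\lambda-\alpha_j$, $\lambda-\alpha_i-\alpha_j$ are proportional to $1+z_i$, $0$, $b(1+z_i+z_i^2)$, $bz_i$. It follows that $E_iy=0$. The weight of $y$ takes the value $-1$ on $h_i$, so $y=0$ by Lemma~\ref{lem:sl2}. Applying $E_j$, and using $F_i^2v\neq0$, gives
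\[ u_j(\lambda)-(a+b)\,u_j(\lambda-\alpha_i)+ab\,u_j(\lambda-2\alpha_i)=0. \]
This holds for infinitely many values of $\lambda(h_j)$. Therefore $K_j(\alpha_i)^{-1}$ and $L_j(\alpha_i)^{-1}$ are the two roots of $(1-at)(1-bt)$; if $K_j=L_j$ we get a double root. So
\[ \{K_j(\alpha_i),L_j(\alpha_i)\}=\{L_i(\alpha_j)^{-1},K_i(\alpha_j)^{-1}\} \]
as multisets. The Dynkin diagram has no cycles, so we can order the pairs one vertex at a time to make these equal as ordered pairs.
\end{proof}

Thus $\Phi$ is a functor $\Cc\to\Rr(K,L)$. By Proposition~\ref{prop:R} and comparison of characters, $\Phi(V_\lambda)$ is the simple module of highest weight $\lambda$. So $\Phi$ is an equivalence of linear categories, and $\Phi(\mathbf 1)\cong\mathbf 1$.

\begin{lem}\label{lem:tensor}
The functor $\Phi$ has a monoidal structure.
\end{lem}
\begin{proof}
Let $x\in\Phi(V_\eta)$ be the highest weight vector represented by the maps $\delta_{\eta,\lambda}$. For $f\in H_\lambda(V',\nu')$ we have $x*f=(1\otimes f)\delta_{\eta,\lambda+\nu'}$. Since $\omega=1$, the map $f\mapsto x*f$ commutes with $T_\mu$ and $\sE^i_\mu$. The normalisation of $E_i$ depends only on the base and on $\mu$. So we obtain a map $\Phi(V')\to\Phi(V_\eta\otimes V')$ of degree $\eta$ which commutes with all $E_i$.

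For any modules $N,N'$, restriction to $x\otimes N$ identifies $\Hom(\Phi(V_\eta)\otimes N,N')$ with the maps $N\to N'$ of degree $\eta$ commuting with all $E_i$. Indeed, by duality and semisimplicity, both are the space of highest weight vectors of weight $\eta$ in $N'\otimes N^*$. Hence there is a unique family of module maps
\[ J:\Phi(V)\otimes\Phi(V')\to\Phi(V\otimes V'), \]
natural in $V$ and $V'$, with $J(x\otimes y)=x*y$ whenever $x$ is a highest weight vector.

Filter $\Phi(V\otimes V')$ by the height of the weight of $f$ in the products $g*f$. By \eqref{eq:Tprod} this is well defined, and the associated graded space is $\Phi(V)\otimes\Phi(V')$. By \eqref{eq:Fprod}, $F_i$ preserves the filtration and acts on the associated graded space as $F_i\otimes1$. Here we use that the normalisation of $F_i$ depends only on the source $V_\kappa$. Now
\[ J(F_ix\otimes y)=F_iJ(x\otimes y)-J(K_ix\otimes F_iy). \]
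Induction on the depth of $x$ shows that $J$ is filtered and induces the identity on associated graded spaces. So $J$ is an isomorphism. It also follows that $J(x\otimes z)=x*z$ for all $x$, whenever $z$ is the lowest weight vector of a simple module.

Finally let $V,V',V''$ be simple. Take a highest weight vector $x\in\Phi(V)$, any $y\in\Phi(V')$, and a lowest weight vector $z\in\Phi(V'')$. Then
\[ J(J\otimes1)(x\otimes y\otimes z)=(x*y)*z=x*(y*z)=J(1\otimes J)(x\otimes y\otimes z). \]
Under the $E_i$ these vectors generate $x\otimes\Phi(V')\otimes\Phi(V'')$, and under the $F_i$ that subspace generates the whole tensor product. So $J$ is associative.
\end{proof}

Together with Proposition~\ref{prop:R}, this proves part 1 of Theorem~\ref{thm:main}.

\subsection{Equivalences between the categories}

\begin{lem}\label{lem:q}
If twists of $\Rep(G_q)$ and $\Rep(G_{q'})$ are equivalent, then $(q_c')^2=q_c^{\pm2}$ for all $c$.
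\end{lem}
\begin{proof}
Consider the subcategory spanned by the weights in the root lattice of $G_c$. It is unaffected by twisting. Its universal grading group is trivial, so its pivotal structure is unique. The dimension of $V_\lambda$ is the value of the Weyl character at the element $t$ of the adjoint torus with $\alpha_i(t)=q_c^{2\epsilon_i}$. These values determine $t$ up to $W$, and hence determine the group generated by the values of the roots at $t$. This group is $\langle q_c^2\rangle$, which is infinite cyclic or of order at most two.
\end{proof}

In Lemma~\ref{lem:datum} we may exchange all the $K_i$ and $L_i$ of one simple factor, which inverts $q_c^2$. In Proposition~\ref{prop:R} we may choose either sign of $q_c$. Apply the reconstruction above to a twist of $\Rep(G_{q'})$. By Lemma~\ref{lem:q}, we find that it is a twist of $\Rep(G_q)$ for every $q$ with $q_c^2=(q_c')^{\pm2}$. It remains to show that $\phi$ is unique. The argument is in the spirit of \cite{NT2}.

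\begin{lem}
If $\Rep(G_q)^\phi\simeq\Rep(G_q)$, then $\phi$ is a coboundary on $X/Q$.
\end{lem}
\begin{proof}
We may take $\phi$ normalised. The equivalence is given by a natural automorphism $J$ of the tensor product with $J_{12,3}J_{1,2}=\phi\,J_{1,23}J_{2,3}$. Let $c(\lambda,\mu)$ be the eigenvalue of $J$ on $\delta_{\lambda,\mu}$. Then
\begin{equation}\label{eq:c}
c(\kappa,\mu)\,c(\kappa+\mu,\nu)=\phi(\kappa,\mu,\nu)\,c(\mu,\nu)\,c(\kappa,\mu+\nu).
\end{equation}
Since $X$ and $X_+$ have the same cohomology, $c$ extends to a solution of \eqref{eq:c} on $X$. As $\phi$ is trivial when one argument lies in $Q$, the function $b(\gamma,\nu)=c(\gamma,\nu)/c(\nu,\gamma)$ is a bicharacter of $Q\times X$.

Fix a simple root $\alpha$, and let $c'(\lambda,\mu)$ be the eigenvalue of $J$ on $\tau_{\lambda,\mu}$. On $H(\kappa,\mu,\nu)$, the operator $J_{12,3}J_{1,2}$ preserves four distinct lines, by Proposition~\ref{prop:nondeg}. So it is a scalar, which gives
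\[ \frac{c'(\kappa,\mu)}{c(\kappa,\mu)}=\frac{c'(\kappa+\mu,\nu)}{c(\kappa+\mu-\alpha,\nu)},\qquad \frac{c'(\mu,\nu)}{c(\mu,\nu)}=\frac{c'(\kappa,\mu+\nu)}{c(\kappa,\mu+\nu-\alpha)}. \]
Thus $c'(\kappa,\mu)/c(\kappa,\mu)$ is a function $r(\kappa+\mu)$ of the sum. For large $\lambda,\nu$ we obtain
\[ \frac{c(\lambda-\alpha,\nu)}{c(\lambda,\nu)}=\frac{r(\lambda+\nu)}{r(\lambda)}=\frac{c(\nu,\lambda-\alpha)}{c(\nu,\lambda)}. \]
Using \eqref{eq:c} at $(\alpha,\lambda-\alpha,\nu)$ and at $(\nu,\lambda-\alpha,\alpha)$, this becomes $b(\alpha,\nu)=1$. Hence $b=1$.

In particular $c$ is a symmetric $2$-cocycle on $Q$, so after changing it by a coboundary it is trivial on $Q\times Q$. Now change it by the coboundary of $x+\gamma\mapsto c(x,\gamma)$, where $x$ runs over coset representatives and $\gamma\in Q$. This makes it trivial on $X\times Q$. Since $b=1$, it is then also trivial on $Q\times X$. By \eqref{eq:c}, $c$ descends to $X/Q$, where it trivialises $\phi$.
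\end{proof}

This proves part 2 of Theorem~\ref{thm:main}.

\end{document}
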